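\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt,topsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

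\title{Full-Density Stagnation Points and the Stokes Conjecture\\ in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stagnation points of the gravity Bernoulli problem $\Delta u=-f(u)$, $|\nabla u|^2=x_n$ in $\R^n$. We prove that, in every dimension, a free surface without overhang has no full-density degenerate stagnation point. No bound on the slope or on the gradient is assumed. The function $f$ may be zero, Lipschitz with $f(0)=0$, or any member of the larger class of Du and Yang.

The main tool is an area estimate for the free surface, derived from a Reilly-type identity. It replaces the two planar ingredients of the known proofs, concentration compactness and the topology of curves.

As an application, we obtain a Stokes conjecture in higher dimensions: the stagnation set is $(n-2)$-rectifiable, has locally finite $\cH^{n-2}$ measure, and the blow-up at almost every one of its points is a unique $120^\circ$ wedge. For general variational solutions, which can have full-density points, we identify the blow-up at $\cH^{n-2}$-almost every stagnation point.
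\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\ge2$, be an open set that meets the hyperplane $\Pi:=\{x_n=0\}$. Let $f$ be continuous on $[0,\infty)$, and put $F(z):=\int_0^zf$. The subject of this paper is the free boundary problem
\begin{equation}\label{eq:P}
\left\{\begin{aligned}
\Delta u&=-f(u)&&\text{in }\Omega\cap\{u>0\},\\
|\nabla u|^2&=x_n&&\text{on }\Omega\cap\partial\{u>0\},
\end{aligned}\right.
\end{equation}
for a function $u\ge0$ that vanishes in $\{x_n\le0\}$. We write $\chi:=\chi_{\{u>0\}}$.

For $n=2$, $u$ is the stream function of a steady gravity wave with vorticity function $f$, and $x_2$ measures depth. The version with $n\ge3$ was put forward by V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11,VW12}. It is not the three-dimensional water wave problem. For $n=3$ and $f=0$ it describes a conducting liquid, occupying $\{u=0\}$, that is lifted against gravity by an electrostatic field.

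The boundary condition degenerates on the set of \emph{stagnation points}
\[
S^u:=\Omega\cap\Pi\cap\partial\{u>0\}.
\]
A \emph{blow-up} at $x^0\in S^u$ is a subsequential limit, as $r\to0^+$, of $u_r(x):=r^{-3/2}u(x^0+rx)$. Blow-ups exist under the growth bound
\begin{equation}\label{eq:growth}
|\nabla u|^2\le Cx_n^+\qquad\text{locally in }\Omega,
\end{equation}
and they are homogeneous of degree $3/2$ because of the following formula.

\begin{theorem}[{\cite[Theorem 3.4 and Remark 4.2]{VW12}}]\label{thm:weiss}
Let $u$ be a variational solution (Definition \ref{def:var}) satisfying \eqref{eq:growth}. For $x$ in a compact subset of $\Omega\cap\Pi$ and small $r$, put
\[
M(x,r):=r^{-n-1}\int_{B_r(x)}\bigl(|\nabla u|^2-uf(u)+z_n\chi\bigr)\,dz-\frac32r^{-n-2}\int_{\partial B_r(x)}u^2\,d\cH^{n-1}+C_0\sqrt r .
\]
If the constant $C_0$ is large enough, then for $0<s<r$
\begin{equation}\label{eq:weiss}
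M(x,r)-M(x,s)\ge2\int_{B_r(x)\setminus B_s(x)}|z-x|^{-n-3}\Bigl((z-x)\cdot\nabla u-\frac32u\Bigr)^2dz .
\end{equation}
\end{theorem}

The density $\Theta(x):=M(x,0^+)$ is at most $\Theta_0:=\int_{B_1}x_n^+\,dx$. Du, Pu and Yang \cite{DPY26} showed that it is positive on $S^u$ in every dimension, so there are no cusps. This leaves the \emph{non-degenerate} points and the \emph{full-density} points,
\[
\cN^u:=\{x\in S^u:\Theta(x)<\Theta_0\},\qquad \Sigma^u:=\{x\in S^u:\Theta(x)=\Theta_0\}.
\]
Every blow-up is nonzero at a point of $\cN^u$ and zero at a point of $\Sigma^u$; see Section \ref{sec:prelim}.

The model non-degenerate solution is the following. Given an $(n-2)$-dimensional subspace $T\subset\Pi$, take polar coordinates $(\rho,\theta)$ in $T^\perp$ with $x_n=\rho\sin\theta$. The \emph{Stokes wedge} with edge $T$ is
\[
u_T:=\tfrac{\sqrt2}{3}\rho^{3/2}\cos\bigl(\tfrac32(\theta-\tfrac\pi2)\bigr)\quad\text{if }\tfrac\pi6<\theta<\tfrac{5\pi}6,\qquad u_T:=0\quad\text{otherwise}.
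\]
We denote its density by $\Theta_S$. For $n=2$ it is the only nonzero blow-up, so the Stokes conjecture reduces to showing that $\Sigma^u$ is empty.

At a point $x^0\in\Sigma^u$ one works with a different normalization. Set
\begin{gather*}
J(r):=\int_{\partial B_r(x^0)}u^2\,d\cH^{n-1},\qquad A(r):=\bigl(r^{1-n}J(r)\bigr)^{1/2},\qquad\phi_r(x):=\frac{u(x^0+rx)}{A(r)},\\
D(r):=\frac1{J(r)}\int_{\partial B_r(x^0)}u\,(x-x^0)\cdot\nabla u\,d\cH^{n-1},\qquad V(r):=\frac r{J(r)}\int_{B_r(x^0)}x_n^+(1-\chi)\,dx .
\end{gather*}
Du and Yang \cite{DY26} control these quantities under the following hypothesis. It holds for $f=0$, whenever $|f(z)|\le Cz$, and for $f(z)=z\log z$.

\begin{assumption}\label{ass}
There are $C,z_0>0$ such that, for $0<z<z_0$,
\[
-Cz(1+|\log z|)\le f(z)\le Cz,\qquad|zf(z)-2F(z)|\le Cz^2 .
\]
\end{assumption}

\begin{theorem}[{\cite[Theorem I, Proposition 1.12 and Corollary 4.4]{DY26}}]\label{thm:DY}
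Let $u$ be a variational solution satisfying \eqref{eq:growth}, let $f$ satisfy Assumption \ref{ass}, and let $x^0\in\Sigma^u$. For small $r$, the function $H(r):=D(r)-V(r)-\frac32+\sqrt r$ is nonnegative and nondecreasing, and almost everywhere
\begin{equation}\label{eq:freq}
H'(r)\ge\frac2{rJ(r)}\int_{\partial B_r(x^0)}\bigl((x-x^0)\cdot\nabla u-D(r)u\bigr)^2d\cH^{n-1}+\frac2r\bigl(V(r)-\sqrt r\bigr)^2 .
\end{equation}
As $r\to0^+$, $V(r)\to0$, $D(r)$ has a finite limit $N\ge3/2$, and $\phi_r$ stays bounded in $W^{1,2}(B_1)$.
\end{theorem}

In the plane, two further steps lead to $\Sigma^u=\emptyset$ \cite{VW11,VW12,DY26}. The concentration-compactness theorem of Evans and M\"uller \cite{EM94} shows that $\phi_r$ converges strongly, and the limit is a multiple of $\rho^N|\sin N\theta|$. This profile vanishes on a ray inside the fluid, which is impossible if the free surface is a simple curve.

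Neither step is available for $n\ge3$. Strong convergence is not known, a difficulty that is also stressed in \cite{KW25}. Moreover, topology gives no obstruction. The limit might vanish on a hypersurface because of a row of very thin tubes of air, like the hollow vortices of \cite{BSS76}. Vertical tubes, closed off at different depths, are compatible even with the free surface being a continuous graph. The purpose of this paper is to overcome both difficulties.

\subsection{Main results}

We say that a weak solution (Definition \ref{def:weak}) has \emph{no overhang} if $\{u>0\}$ lies locally on one side of
\[
\Gamma:=\Omega\cap\partial\{u>0\}\cap\{x_n>0\}
\]
and the unit normal $\nu$ pointing into $\{u>0\}$ satisfies $\nu_n\ge0$. This is the case if $\{u>0\}=\{x_n>h(x')\}$ with $h$ continuous. Vertical tangents are allowed, and nothing is assumed about $\Gamma$ as it approaches $\Pi$.

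\begin{mainthm}\label{thm:I}
Let $n\ge2$, let $f$ satisfy Assumption \ref{ass}, and let $u$ be a weak solution of \eqref{eq:P} with no overhang. Then \eqref{eq:growth} holds and $\Sigma^u=\emptyset$.
\end{mainthm}

In two dimensions, the Stokes conjecture for graphs says that $S^u$ is locally finite and consists of $120^\circ$ corners. Theorem \ref{thm:I} leads to its counterpart in higher dimensions.

\begin{mainthm}[Stokes conjecture in higher dimensions]\label{thm:II}
Let $n\ge3$, and let $f$ and $u$ be as in Theorem \ref{thm:I}.
\begin{enumerate}
\item At every $x^0\in S^u$ there are $c,C>0$ with $cr^{3/2}\le\sup_{B_r(x^0)}u\le Cr^{3/2}$ for small $r$.
\item $S^u$ is countably $(n-2)$-rectifiable and has locally finite $\cH^{n-2}$ measure.
\item For $\cH^{n-2}$-a.e.\ $x^0\in S^u$ there is a subspace $T$ such that $u_r\to u_T$ as $r\to0^+$, locally uniformly and in $W^{1,2}_\loc(\R^n)$. If $\{u>0\}=\{x_n>h(x')\}$ near $x^0$, then
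\[
h(x')=\tfrac1{\sqrt3}\dist\bigl((x',0)-x^0,T\bigr)+o\bigl(|(x',0)-x^0|\bigr).
\]
\item Outside a subset of $S^u$ of Hausdorff dimension at most $n-3$, which is countable if $n=3$, at least one blow-up is a Stokes wedge.
\end{enumerate}
\end{mainthm}

The next theorem makes no assumption on the free surface. It gives the convergence result of \cite{DY26} in every dimension, outside an $\cH^{n-2}$-null set.

\begin{mainthm}\label{thm:III}
Let $n\ge3$, and let $u$ be a variational solution satisfying \eqref{eq:growth}.
\begin{enumerate}
\item For any continuous $f$, the set $\cN^u$ is relatively open in $S^u$, and all conclusions of Theorem \ref{thm:II} hold with $\cN^u$ in place of $S^u$.
\item If $f$ satisfies Assumption \ref{ass}, then $\Sigma^u$ is countably $(n-2)$-rectifiable. For $\cH^{n-2}$-a.e.\ $x^0\in\Sigma^u$, the frequency $N$ is an integer, $N\ge2$, and there is a subspace $T$ such that
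\[
\phi_r\to c_{n,N}\,\rho^N|\sin N\theta|\,\chi_{\{x_n>0\}}\qquad\text{strongly in }W^{1,2}_\loc(\R^n)\text{ as }r\to0^+.
\]
\end{enumerate}
\end{mainthm}

Three examples show the role of the hypotheses and of the exceptional sets.

\begin{example}
If $f\equiv-1$, then $u=\frac12(x_n^+)^2$ has no overhang and $\Sigma^u=\Pi$. Thus Theorem \ref{thm:I} needs a condition on $f$.
\end{example}

\begin{example}\label{ex:abs}
Let $f=0$. For small complex $w$ with $\operatorname{Im}w>0$, write $x_{n-1}+ix_n=w+iw^2$, and let $v:=\frac1{12}\operatorname{Im}(1+4w^2)^{3/2}$. Then $v$ is harmonic in $\{x_n>x_{n-1}^2\}$. On the boundary of this set, $v=0$ and $|\nabla v|^2=w^2=x_n$. The function $u=|v|$, extended by zero, is a weak solution near the origin. It satisfies \eqref{eq:growth}, and $\Sigma^u=\{x_{n-1}=x_n=0\}$. So the dimension in Theorem \ref{thm:III}(ii) is attained, and one-sidedness cannot be dropped from Theorem \ref{thm:I}.
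\end{example}

\begin{example}
In $\R^3$, take the circular cone about the $x_3$-axis that carries a positive harmonic function of degree $3/2$ with zero boundary values. A multiple of this function solves \eqref{eq:P} with $f=0$ and has no overhang. Adding $n-3$ dummy variables shows that the dimension in Theorem \ref{thm:II}(iv) is optimal.
\end{example}

\begin{remark}
For $n\ge3$ we do not know whether Theorem \ref{thm:I} remains true for one-sided free surfaces that overhang.
\end{remark}

We now state the two estimates behind Theorem \ref{thm:I}. Fix a smooth convex function $\psi$ with $\psi(t)=\frac34-t$ for $t\le\frac12$ and $\psi(t)=0$ for $t\ge1$. Define
\[
\zeta_r:=\frac{\phi_r}{x_n}\,\psi\Bigl(\frac{x_n\partial_n\phi_r}{\phi_r}\Bigr)\quad\text{in }\{\phi_r>0\},\qquad\zeta_r:=0\quad\text{elsewhere}.
\]
Thus $\zeta_r$ vanishes wherever $\phi_r/x_n$ is nondecreasing in $x_n$. Let $\mu_r$ be the part of the measure $\Delta\phi_r$ that is carried by the free boundary. In both propositions, $f$ and $u$ are as in Theorem \ref{thm:I}, and we suppose for contradiction that $x^0\in\Sigma^u$.

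\begin{proposition}[Area estimate]\label{prop:area}
For every $\eta\in C_c^\infty(\{x_n>0\})$ there is a constant $C$ such that
\[
\int\eta^2\,d\mu_r\le C\int_{\spt\eta}\zeta_r\,dx+o(1)\qquad\text{as }r\to0^+.
\]
\end{proposition}

\begin{proposition}[Asymptotic monotonicity]\label{prop:zeta}
As $r\to0^+$, $\zeta_r\to0$ in $L^1_\loc(\{x_n>0\})$.
\end{proposition}

\begin{remark}
The heuristic is a mismatch of exponents. A thin tube of air without overhang can only narrow as $x_n$ increases, so the flux through its wall grows at most like $x_n^{1/2}$. The vanishing of $u$ on $\Pi$ forces this flux to grow at least like $x_n$. The number $\frac34$ in the definition of $\psi$ lies between the two exponents. The proofs use neither strong convergence of $\phi_r$ nor a classification of its limits.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the definitions, the compactness statements and the proof of \eqref{eq:growth}. Proposition \ref{prop:area} is proved in Section \ref{sec:area}, and Proposition \ref{prop:zeta} and Theorem \ref{thm:I} in Section \ref{sec:nonexist}. Section \ref{sec:rect} treats rectifiability and uniqueness of blow-ups. Section \ref{sec:measure} contains the measure bound and completes the proofs of Theorems \ref{thm:II} and \ref{thm:III}.

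\subsection{Related works and historical notes}

The conjecture of Stokes \cite{Sto80} was proved for symmetric monotone irrotational waves by Amick, Fraenkel and Toland \cite{AFT82} and by Plotnikov \cite{Plo02}. V\u{a}rv\u{a}ruc\u{a} \cite{Var09} treated symmetric waves with vorticity. The approach through monotonicity and frequency formulas is due to V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11,VW12}. Their formulas hold in all dimensions, but their exclusion of full-density points is planar, as is that of \cite{DY26}. Cusps were excluded in all dimensions in \cite{DPY26}. Du, Yang and Zhang \cite{DYZ26} derived \eqref{eq:growth} for planar irrotational variational solutions. For \emph{minimizers} of functionals with degenerate weights, the contact set was stratified by McCurdy \cite{McC24}. We know of no earlier bound on the size of $S^u$ for general solutions of \eqref{eq:P} with $n\ge3$.

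Several ideas below are borrowed. Pairing $|\nabla u|$ with a solution of the linearized equation goes back to Sternberg and Zumbrun \cite{SZ98}. Kamburov and Wang \cite{KaW24} proved non-degeneracy for \emph{stable} solutions of the one-phase problem. Our solutions are not assumed to be stable, and $\zeta_r$ measures the failure of the sign that would give stability. Lemma \ref{lem:reilly} is a variant of Reilly's formula \cite{Rei77}. Sections \ref{sec:rect} and \ref{sec:measure} use the methods of Cheeger and Naber \cite{CN13} and of Naber and Valtorta \cite{NV17}. These were adapted to frequency functions in \cite{DMSV18}, and to Bernoulli problems with non-degenerate weight by Edelen and Engelstein \cite{EE19} and by Kriventsov and Weiss \cite{KW25}. From \cite{KW25} we also take the observation that approximate symmetry restores strong convergence.

\section{Notations and notions of solutions}\label{sec:prelim}

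We write $x=(x',x_n)$, $B_r:=B_r(0)$ and $B_r^+:=B_r\cap\{x_n>0\}$. Subscripts on scalar functions denote partial derivatives where no confusion can arise. Integrals over hypersurfaces are taken with respect to $\cH^{n-1}$.

\begin{definition}[Variational solutions]\label{def:var}
A function $u\in W^{1,2}_\loc(\Omega)\cap C^0(\Omega)\cap C^2(\{u>0\})$ is a variational solution if $u\ge0$, $u=0$ in $\{x_n\le0\}$, $\Delta u=-f(u)$ in $\{u>0\}$, and
\begin{equation}\label{eq:inner}
\int\Bigl(\bigl(|\nabla u|^2-2F(u)\bigr)\dv\xi-2\nabla u\,D\xi\,\nabla u+\chi\dv(x_n\xi)\Bigr)dx=0\qquad\text{for all }\xi\in C^1_c(\Omega;\R^n).
\end{equation}
\end{definition}

\begin{definition}[Weak solutions]\label{def:weak}
A variational solution is a weak solution if $\Gamma$ is locally a $C^{2,\alpha}$ hypersurface.
\end{definition}

These are the notions used in \cite{VW12,DY26}. If $\{u>0\}$ lies on one side of $\Gamma$, then $u$ is of class $W^{2,p}$ up to $\Gamma$ for all $p<\infty$, and \eqref{eq:inner} gives $\nabla u=\sqrt{x_n}\,\nu$ on $\Gamma$.

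For any variational solution, testing the equation with truncations of $u$ shows that
\begin{equation}\label{eq:basic}
\mu:=\Delta u+f(u)\chi\ \text{ is a nonnegative measure on }\partial\{u>0\},\qquad\tfrac12\Delta(u^2)=|\nabla u|^2-uf(u).
\end{equation}
The second identity gives the Caccioppoli inequality. It also gives convergence of the local Dirichlet energies, hence strong $W^{1,2}_\loc$ convergence, for any sequence of rescalings whose right-hand sides tend to zero and which converges in $L^2_\loc$ to a locally Lipschitz function that is harmonic where positive.

The next lemma is essentially in \cite{DPY26}. We include a proof because we need centers outside $\Pi$.

\begin{lemma}\label{lem:density}
Let $u$ be a variational solution satisfying \eqref{eq:growth}, and let $x^0\in\Omega\cap\Pi$. Near $x^0$ we have $\sqrt{x_n}\,|\nabla\chi|\le C(\mu+\chi\,dx)$ in $\{x_n>0\}$. Moreover, there are $c,r_0>0$ such that
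\begin{equation}\label{eq:density}
\int_{B_r(z)}\sqrt{x_n^+}\,\chi\,dx\ge cr^{n+1/2}\qquad\text{for }z\in B_{r_0}(x^0)\cap\overline{\{u>0\}},\ r\le r_0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:inner}, $x_n\nabla\chi=2f(u)\nabla u-\dv(|\nabla u|^2I-2\nabla u\otimes\nabla u)$. If $u$ is replaced by a mollification $u_\eps$, the last divergence equals $-2\Delta u_\eps\nabla u_\eps$. Letting $\eps\to0$ and using \eqref{eq:growth} gives the first claim.

Put $E:=B_s(z)\cap\{u>0\}$, $m(s):=\int_E\sqrt{x_n}>0$ and $p(s):=\int_{\{x_n>0\}}\sqrt{x_n}\,d|\nabla\chi_E|$. By \eqref{eq:growth}, $\mu(B_s(z))\le Cm'(s)+C|E|$ for a.e.\ $s$. Hence $p\le Cm'+C|E|$. For $w:=(\sqrt{x_n^+}-\delta)^+$, integration by parts gives $\int_E\partial_nw\le p$, so $w\chi_E$ has total variation at most $2p$. We apply the Sobolev inequality and let $\delta\to0$ to find
\[
\int_Ex_n^{-1/2}\le2p,\qquad\int_Ex_n^{n/(2n-2)}\le Cp^{n/(n-1)}.
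\]
The first bound gives $|E|\le2\sqrt{2r_0}\,p$, so $p\le Cm'$ if $r_0$ is small. H\"older's inequality and both bounds give $m\le Cp^{(2n+1)/(2n-1)}$. Therefore $(m^{2/(2n+1)})'\ge c$.
\end{proof}

\begin{lemma}\label{lem:uc}
Let $w\ge0$ be locally Lipschitz in $\R^n$, harmonic in $\{w>0\}$, and zero in $\{x_n\le0\}$. If $\int(|\nabla w|^2\dv\xi-2\nabla w\,D\xi\,\nabla w)=0$ for all $\xi\in C^1_c(\R^n;\R^n)$, then $w\equiv0$.
\end{lemma}

\begin{proof}
Let $j(r)$ be the mean of $w^2$ over $\partial B_r(-e_n)$. It is nondecreasing and vanishes for $r\le1$. The hypothesis gives the Pohozaev identity, and $\frac12\Delta(w^2)=|\nabla w|^2$. So Almgren's frequency $rj'/(2j)$ is nondecreasing where $j>0$. If $w\not\equiv0$, then $(\log j)'$ stays bounded as $r$ decreases to the last zero of $j$, which is absurd.
\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Let $u$ be a variational solution satisfying \eqref{eq:growth}, let $x^j\in S^u$ converge in $\Omega$, and let $r_j\to0$. Along a subsequence, $r_j^{-3/2}u(x^j+r_j\cdot)\to u_0$ locally uniformly and in $W^{1,2}_\loc$, and $\chi(x^j+r_j\cdot)\to\chi_0$ in $L^1_\loc$. The function $u_0$ is harmonic where positive, and $(u_0,\chi_0)$ satisfies \eqref{eq:inner} with $F=0$. For $s>0$,
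\[
M(x^j,sr_j)\to M_0(s):=s^{-n-1}\int_{B_s}\bigl(|\nabla u_0|^2+x_n\chi_0\bigr)-\frac32s^{-n-2}\int_{\partial B_s}u_0^2 .
\]
Moreover:
\begin{enumerate}
\item If $u_0=0$ in $B_s$, then $\chi_0=1$ a.e.\ in $B_s^+$ and $M_0(s)=\Theta_0$.
\item If $\chi_0=1$ a.e.\ in $\{x_n>0\}$, then $u_0\equiv0$.
\item If $u_0\not\equiv0$ is homogeneous of degree $3/2$ and invariant along an $(n-2)$-dimensional subspace $T\subset\Pi$, then $u_0=u_T$, $\chi_0=\chi_{\{u_T>0\}}$ and $M_0\equiv\Theta_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rescalings are locally equi-Lipschitz, and the rescaled right-hand sides are $O(r_j^{1/2})$. Since $\mu(B_r(x^j))\le Cr^{n-1/2}$, Lemma \ref{lem:density} bounds the rescaled $\chi$ in $BV_\loc(\{x_n>0\})$. This gives the convergence statements. The limit $\chi_0$ is a characteristic function, equal to $1$ on $\{u_0>0\}$. By \eqref{eq:inner}, it is locally constant in the interior of $\{u_0=0\}\cap\{x_n>0\}$. Now (i) follows from \eqref{eq:density}, and (ii) from Lemma \ref{lem:uc}.

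In (iii), each component of $\{u_0>0\}$ is a wedge of opening $2\pi/3$, and only one fits in a half-space. In it, $|\nabla u_0|^2=c\rho$ with $c>0$. By \eqref{eq:growth}, neither face lies in $\Pi$. On each face, \eqref{eq:inner} gives $c\rho=x_n(1-\chi_0^{\rm out})$, where $\chi_0^{\rm out}\in\{0,1\}$ is the value outside. So $\chi_0^{\rm out}=0$ and $\sin\theta=c$ on both faces, which forces $c=\frac12$ and $u_0=u_T$.
\end{proof}

If $x^j=x^0$ is fixed, then $u_0$ is homogeneous by \eqref{eq:weiss}, and $\Theta(x^0)=s^{-n-1}\int_{B_s}x_n\chi_0$ for all $s$. By (i) and (ii), $u_0\equiv0$ if and only if $x^0\in\Sigma^u$. Since $M(\cdot,r)$ is continuous, $\Theta$ is upper semicontinuous. Hence $\cN^u$ is relatively open in $S^u$, and the bounds in Theorem \ref{thm:II}(i) hold at each of its points.

\begin{lemma}\label{lem:phi}
In the setting of Theorem \ref{thm:DY}, put $Q_r:=r^{3/2}/A(r)$ and $g_r:=-r^2f(A(r)\phi_r)/A(r)$. For each $R>0$ the following hold as $r\to0^+$.
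\begin{enumerate}
\item $Q_r\to\infty$, $A(Rr)/A(r)\to R^N$, and $\limsup\int_{B_R}|\nabla\phi_r|^2\le CR^{n+2N-2}$, with $C$ independent of $R$.
\item $x\cdot\nabla\phi_r-N\phi_r\to0$ in $L^2_\loc(\R^n\setminus\{0\})$. Every weak limit $\phi_0$ of $\phi_r$ is homogeneous of degree $N$, and $\int_{\partial B_1}\phi_0^2=1$.
\item In $B_R$, $\phi_r$ is uniformly bounded, $|g_r|\le\eps_r\sqrt{\phi_r}$ and $r^2|F(A(r)\phi_r)|/A(r)^2\le\eps_r$, where $\eps_r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All blow-ups vanish, so $Q_r\to\infty$. The rest of (i) follows from $(\log A)'=D/r$ and the bound on $\phi_{Rr}$ in $W^{1,2}(B_1)$. Part (ii) follows by integrating \eqref{eq:freq}, since $D\to N$, together with compactness of the trace. As $\Delta\phi_r\ge-Cr^2\phi_r$, the $L^2$ bound gives a local $L^\infty$ bound. Finally $|\log A(r)|\le C|\log r|$, so $|g_r|\le Cr^2\phi_r(|\log r|+|\log\phi_r|)$. The term with $F$ is estimated in the same way.
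\end{proof}

\begin{lemma}\label{lem:growth}
If $u$ is a weak solution and $\{u>0\}$ lies locally on one side of $\Gamma$, then \eqref{eq:growth} holds.
\end{lemma}

\begin{proof}
It suffices to work near a point of $\Pi$. Since $\Delta u\ge-C$, comparison in a half-ball gives $u\le Cx_n^+$. In $\{u>0\}$, the function $P:=|\nabla u|^2+2F(u)-x_n$ satisfies $\Delta P=2|D^2u|^2-2f(u)^2\ge-C$ in the sense of distributions, and $P=0$ on $\Gamma$. So $P^+$, extended by zero, is continuous and satisfies $\Delta P^+\ge-C$ in $\{x_n>0\}$. The mean value inequality gives
\begin{equation}\label{eq:mean}
P^+(x)\le Cx_n^{-n}\int_{B_{x_n/4}(x)}|\nabla u|^2+Cx_n .
\end{equation}
By the Caccioppoli inequality the right-hand side is bounded, so $u$ is Lipschitz.

If $z^j\in\Pi$ converge and $r_j\to0$, then a subsequence of $u(z^j+r_j\cdot)/r_j$ converges strongly in $W^{1,2}_\loc$. By \eqref{eq:inner}, the limit satisfies the hypotheses of Lemma \ref{lem:uc}, so it is zero. By \eqref{eq:mean}, $P^+$ therefore extends continuously by $0$ to $\Pi$. A second comparison in a half-ball gives $P^+\le Cx_n$, and $|F(u)|\le Cx_n$.
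\end{proof}

\section{The area estimate}\label{sec:area}

In this section and the next, $f$ and $u$ are as in Theorem \ref{thm:I}, and we suppose that $x^0\in\Sigma^u$. Lemma \ref{lem:growth} allows us to use Lemma \ref{lem:phi}. Fix $R$, let $r$ be small, and drop it from the notation: $v:=\phi_r$, $g:=g_r$, $Q:=Q_r$, $\eps:=\eps_r$, $\zeta:=\zeta_r$. Let $\cO:=\{v>0\}$, let $\Gamma$ now denote the rescaled free boundary, and put $q:=Q\sqrt{x_n}$. In $B_R^+$ we have
\begin{equation}\label{eq:data}
\begin{gathered}
\Delta v=g\ \text{ in }\cO,\qquad|g|\le\eps\sqrt v,\qquad v\le C,\qquad\|\nabla v\|_{L^2}\le C,\qquad|\nabla v|\le Cq,\\
\nabla v=q\nu\ \text{ and }\ \nu_n\ge0\ \text{ on }\Gamma,\qquad d\mu_r=q\,d\cH^{n-1}|_\Gamma .
\end{gathered}
\end{equation}
The constants do not depend on $r$. Volume integrals are taken over $\cO$.

Put $a:=v/x_n$ and $t:=v_n/a$, so that $\zeta=a\psi(t)$. We abbreviate $\psi':=\psi'(t)$, $\psi'':=\psi''(t)$ and $\hat\psi:=\psi(t)-t\psi'(t)$. By convexity, $-1\le\psi'\le0$ and $0\le\hat\psi\le\frac34$, with $\hat\psi=0$ for $t\ge1$. Also $\psi(t)\ge(\frac34-t)^+$. We have
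\begin{equation}\label{eq:zeta}
0\le\zeta\le a+(v_n)^-,\qquad\nabla\zeta=\hat\psi\nabla a+\psi'\nabla v_n,\qquad\Delta a=\frac g{x_n}+\frac{2a}{x_n^2}(1-t).
\end{equation}
Thus $\zeta$ is of class $W^{1,2}$ up to $\Gamma$. Because $\nu_n\ge0$, it tends to zero at $\Gamma$. We first show that it is almost subharmonic across $\Gamma$.

\begin{lemma}\label{lem:sub}
Put $Y:=\nabla\zeta-\psi'g\,e_n$ and $\mathsf e:=|g|/x_n+(\max\psi'')\,x_ng^2/v$. If $0\le\varphi\in W^{1,2}(\cO\cap B_R)$ vanishes outside a compact subset of $B_R^+$, then
\[
\sigma(\varphi):=\int\bigl(\mathsf e\,\varphi-Y\cdot\nabla\varphi\bigr)\ge0 .
\]
Note that $\varphi$ need not vanish on $\Gamma$.
\end{lemma}

\begin{proof}
For smooth $v$, with $g=\Delta v$, the relation $\nabla v_n-t\nabla a=a\nabla t$ gives
\[
\dv Y=\hat\psi\,\Delta a+\psi''\bigl(a|\nabla t|^2-g\,t_n\bigr).
\]
Both $Y$ and the right-hand side involve at most two derivatives of $v$. By mollification, the identity holds in $\cO$ in the sense of distributions. Since $\hat\psi(1-t)\ge0$ and $a|\nabla t|^2-gt_n\ge-g^2/a$, we get $\dv Y\ge-\mathsf e$ in $\cO$.

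By density we may assume that $\varphi$ is Lipschitz. Let $b$ be smooth and concave, with $b(0)=0$ and $b=1$ on $[1,\infty)$, and put $b_\delta(s):=b(s/\delta)$. The function $\varphi\,b_\delta(v)$ vanishes on $\Gamma$, so
\[
\int b_\delta(v)\bigl(\mathsf e\,\varphi-Y\cdot\nabla\varphi\bigr)\ge\int\varphi\,b_\delta'(v)\nabla\zeta\cdot\nabla v-\int\varphi\,b_\delta'(v)\psi'g\,v_n .
\]
We integrate by parts in the first term on the right, using $\zeta=0$ on $\Gamma$ and $b_\delta''\le0$. That term is at least $-\int\zeta\,b_\delta'(v)(\varphi g+\nabla\varphi\cdot\nabla v)$. Since $\nabla v\ne0$ on $\Gamma$, the integral of $b_\delta'(v)$ over $\cO\cap\spt\varphi$ stays bounded as $\delta\to0$. On its support, $\zeta$ and $g$ tend to zero uniformly. Letting $\delta\to0$ proves the lemma.
\end{proof}

\begin{lemma}[Reilly-type identity]\label{lem:reilly}
Let $\xi\in C_c^\infty(B_R^+)$. Let $X$ be a $W^{1,2}$ vector field on $\cO$ near $\spt\xi$, with trace $q(e_n-\nu_n\nu)$ on $\Gamma$. Then
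\[
\int\xi\Bigl(\sum_{j,k}\partial_kX_j\,v_{jk}-g\dv X\Bigr)+\int\nabla\xi\cdot\bigl(D^2v\,X-gX\bigr)=-\frac{Q^2}2\int_\Gamma\xi\,(1-\nu_n^2).
\]
\end{lemma}

\begin{proof}
For $W^{1,2}$ fields $X,W$ put $Z:=(X\cdot\nabla)W-X\dv W$ and
\[
\mathcal B(X,W):=\int\xi\Bigl(\sum_{j,k}\partial_kX_j\,\partial_jW_k-\dv X\dv W\Bigr)+\int\nabla\xi\cdot Z .
\]
For smooth fields the integrand is $\dv(\xi Z)$. By density, $\mathcal B(X,W)=-\int_\Gamma\xi\,Z\cdot\nu$ for fields that are $C^1$ up to $\Gamma$, and $\mathcal B(X,W)=0$ if either field has zero trace. So $\mathcal B$ depends only on the traces.

The left-hand side in the lemma is $\mathcal B(X,\nabla v)$. The traces $q(e_n-\nu_n\nu)$ and $q\nu$ are of class $C^1$, so we may replace both fields by $C^1$ extensions. As $X$ is tangent to $\Gamma$ and $|\nu|=1$, we obtain $Z\cdot\nu=X\cdot\nabla q=\frac12Q^2(1-\nu_n^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:area}]
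Choose $R$ with $\spt\eta\subset B_R^+$, and put $\xi:=\eta^2$. For small $r$ we have $q\ge1$ on $\spt\eta$. Constants may now depend on $\eta$.

\emph{Step 1. The test field.} Fix a smooth, positive, convex, radial function $\Phi(p)$ on $\R^n$ with $\Phi(p)=|p|$ for $|p|\ge1$ and positive definite Hessian at $0$. Then $|\Phi_p|\le1$ and $0\le\Phi_{pp}\le C\Phi^{-1}I$. In the directions orthogonal to $p$, $\Phi_{pp}\ge c\,\Phi^{-1}I$. From now on $\Phi$, $\Phi_p$, $\Phi_{pp}$ are evaluated at $\nabla v$, and $\nabla\Phi=D^2v\,\Phi_p$ is the gradient of the composition.

In a frame whose last vector is parallel to $\nabla v$, the quantity $\Phi_{pp}:(D^2v)^2$ controls every entry of $D^2v$ except the last diagonal one. That entry is determined by the others and by $\Delta v=g$. With Young's inequality this gives
\begin{equation}\label{eq:kato}
\mathcal K:=\Phi_{pp}:\bigl((D^2v)^2-gD^2v\bigr)\ge c\,\frac{|D^2v|^2}\Phi-Cg^2 .
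\end{equation}
Define
\[
\varrho:=\tfrac34a-\zeta,\qquad\Psi:=v_n-\varrho=a\bigl(t-\tfrac34+\psi(t)\bigr)\ge0,\qquad X:=\Phi e_n-\Psi\Phi_p .
\]
On $\spt\eta$, both $\Phi$ and $\Psi$ are bounded by $C(1+|\nabla v|)$. On $\Gamma$ we have $\Phi=q$, $\Phi_p=\nu$ and $\Psi=q\nu_n$, so Lemma \ref{lem:reilly} applies to $X$.

\emph{Step 2. The identity.} Differentiating $X$ gives
\begin{align*}
\sum_{j,k}\partial_kX_j\,v_{jk}-g\dv X&=\nabla\varrho\cdot(\nabla\Phi-g\Phi_p)-\Psi\mathcal K,\\
D^2v\,X&=\Phi\nabla\varrho+\Phi\nabla\Psi-\Psi\nabla\Phi .
\end{align*}
Thus the left-hand side in Lemma \ref{lem:reilly} contains the term $\int\nabla\varrho\cdot\nabla(\xi\Phi)$. Since $\Phi\,\partial_\nu a=q^2/x_n=Q^2$ on $\Gamma$,
\[
\int\nabla a\cdot\nabla(\xi\Phi)=-\int\xi\Phi\,\Delta a-Q^2\int_\Gamma\xi .
\]
Inserting this and using $\frac34-\frac12(1-\nu_n^2)=\frac14+\frac12\nu_n^2$, we arrive at
\begin{equation}\label{eq:main}
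Q^2\int_\Gamma\xi\Bigl(\frac14+\frac{\nu_n^2}2\Bigr)+\int\xi\,\Psi\mathcal K=I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&:=-\int\nabla\zeta\cdot\nabla(\xi\Phi)+\int\xi g\,\Phi_p\cdot\nabla\zeta,\\
I_2&:=\int\nabla\xi\cdot(\Phi\nabla\Psi-\Psi\nabla\Phi),\\
I_3&:=-\frac34\int\xi\bigl(\Phi\,\Delta a+g\,\Phi_p\cdot\nabla a\bigr)-\int g\,X\cdot\nabla\xi .
\end{align*}

\emph{Step 3. The three terms.} By \eqref{eq:data} and \eqref{eq:zeta}, $|I_3|\le C\int_{\spt\eta}(1+|\nabla v|^2)\le C$.

In $I_1$, write $\nabla\zeta=Y+\psi'g\,e_n$ in the first integral and use \eqref{eq:zeta} in the second. The terms containing $\partial_n\Phi=\Phi_p\cdot\nabla v_n$ cancel, and
\[
I_1=-\int Y\cdot\nabla(\xi\Phi)-\int\psi'g\,\Phi\,\xi_n+\int\xi g\,\hat\psi\,\Phi_p\cdot\nabla a\le\sigma(\xi\Phi)+C .
\]
Since $\Phi\le CQ$ on $\spt\eta$, Lemma \ref{lem:sub} with $\varphi=(CQ-\Phi)\xi$ gives $I_1\le CQ\,\sigma(\xi)+C$.

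In $I_2$, write $\Phi\nabla\Psi-\Psi\nabla\Phi=\nabla(\Phi\Psi)-2\Psi\nabla\Phi$ and integrate by parts:
\[
I_2=-\int\Phi\Psi\,\Delta\xi-\int_\Gamma q^2\nu_n\,\partial_\nu\xi-2\int\Psi\,\nabla\xi\cdot\nabla\Phi .
\]
The first term is bounded. The third is at most $c\int\xi\Psi|D^2v|^2/\Phi+C\int\Phi\Psi|\nabla\eta|^2$, with $c$ as in \eqref{eq:kato}. For the second, take $\tilde\eta\in C_c^\infty(B_R^+)$ with $\tilde\eta\ge|\nabla\xi|$. As $\dv(|\nabla v|^2e_n-2v_n\nabla v)=-2gv_n$, we have
\[
\int_\Gamma\tilde\eta\,q^2\nu_n=\int\bigl(|\nabla v|^2\tilde\eta_n-2v_n\nabla v\cdot\nabla\tilde\eta-2\tilde\eta\,gv_n\bigr)\le C .
\]
Because $\nu_n\ge0$, this bounds the second term. Altogether $I_2\le\int\xi\Psi\mathcal K+C$.

\emph{Step 4. Conclusion.} Now \eqref{eq:main} yields $Q^2\int_\Gamma\xi\le CQ\,\sigma(\xi)+C$, and hence $\int\xi\,d\mu_r\le C\sigma(\xi)+C/Q$. Finally,
\[
\sigma(\xi)=\int\bigl(\zeta\Delta\xi+\mathsf e\,\xi+\psi'g\,\xi_n\bigr)\le C\int_{\spt\eta}\zeta+C\eps .
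\]
Since $Q\to\infty$ and $\eps\to0$, the proposition follows.
\end{proof}

\section{Nonexistence of full-density points}\label{sec:nonexist}

We keep the notation of Section \ref{sec:area}. The function $\zeta$ is almost a subsolution with the same zero boundary values as $v$, but it scales with one power less. The next proof shows that this forces it to vanish in the limit.

\begin{proof}[Proof of Proposition \ref{prop:zeta}]
\emph{Step 1. Comparison of $\zeta$ and $v$.} Hardy's inequality on vertical segments gives $\|a\|_{L^2(B_R)}\le2\|v_n\|_{L^2(B_R)}$. Hence
\begin{equation}\label{eq:hardy}
\|\zeta\|_{L^2(B_R)}\le3\|\nabla v\|_{L^2(B_R)} .
\end{equation}
Let $0\le\eta\in C_c^\infty(B_R^+)$. Lemma \ref{lem:sub} with $\varphi=v\eta$, and the equation for $v$ tested with $\zeta\eta$, give
\[
\int\nabla\zeta\cdot\nabla(v\eta)\le\int\bigl(\mathsf e\,v\eta+\psi'g\,\partial_n(v\eta)\bigr),\qquad\int\nabla v\cdot\nabla(\zeta\eta)=-\int g\zeta\eta .
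\]
We subtract, integrate by parts, and use $\mathsf e\,v\le C\eps(1+a)$ to obtain
\begin{equation}\label{eq:wronskian}
\int\zeta\bigl(v\Delta\eta+2\nabla v\cdot\nabla\eta\bigr)\ge-C\eps\int\Bigl(\eta\,(1+a+|\nabla v|)+v|\nabla\eta|\Bigr).
\end{equation}
This inequality extends to all $0\le\eta\in C_c^\infty(B_R)$. Indeed, for fixed $r$ we have $v=O(x_n^{3/2})$ and $\zeta+|\nabla v|=O(x_n^{1/2})$. So cutting off $\eta$ in the layer $\{x_n<\delta\}$ produces errors that vanish as $\delta\to0$.

\emph{Step 2. The limit.} Let $r_j\to0$. Along a subsequence, $\phi_{r_j}\to\phi_0$ in $L^2_\loc$ and $\zeta_{r_j}\rightharpoonup\zeta_0\ge0$ weakly in $L^2_\loc$. By \eqref{eq:hardy} and Lemma \ref{lem:phi},
\begin{equation}\label{eq:upper}
\int_{B_R}\phi_0\zeta_0\,dx\le CR^{n+2N-1}\qquad\text{for all }R>0.
\end{equation}
Given $0\le\vartheta\in C_c^\infty(0,\infty)$, use the function $\eta(x)=\int_{|x|}^\infty\vartheta(s)s^{1-n}\,ds$ in \eqref{eq:wronskian}. Only the radial derivative of $v$ appears on the left, and by Lemma \ref{lem:phi}(ii) it converges strongly on $\spt\nabla\eta$ to $N\phi_0/|x|$. With $m(s):=s^{1-n}\int_{\partial B_s}\phi_0\zeta_0\ge0$, the limit of \eqref{eq:wronskian} is
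\[
-\int_0^\infty m(s)\Bigl(\vartheta'(s)+\frac{2N}s\vartheta(s)\Bigr)ds\ge0 .
\]
So $s^{-2N}m(s)$ is nondecreasing. If $m\not\equiv0$, then $\int_{B_R}\phi_0\zeta_0\ge cR^{n+2N}$ for large $R$, contradicting \eqref{eq:upper}. Hence $\phi_0\zeta_0=0$, and therefore $\phi_r\zeta_r\to0$ in $L^1_\loc$ as $r\to0^+$.

\emph{Step 3. The set where $v$ is small.} Let $0\le\eta\in C_c^\infty(B_R^+)$ and $0<\delta<1$. Testing the equation with $\eta\min(v,\delta)$ gives $\int_{\{v<\delta\}}\eta|\nabla v|^2\le C\delta$. Since $\zeta\le a+|\nabla v|$, it follows that
\[
\int\eta\,\zeta\le C\sqrt\delta+\frac1\delta\int\eta\,v\zeta .
\]
Let $r\to0^+$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
The growth bound is Lemma \ref{lem:growth}. Suppose that $x^0\in\Sigma^u$, and let $\phi_0$ be a weak limit of $\phi_r$. By Propositions \ref{prop:area} and \ref{prop:zeta}, $\Delta\phi_r=g_r+\mu_r\to0$ in the sense of distributions in $\{x_n>0\}$. So $\phi_0$ is a nonnegative harmonic function in the half-space with zero trace on $\Pi$. It is therefore a multiple of $x_n$. But $\phi_0$ is nonzero and homogeneous of degree $N\ge3/2$, a contradiction.
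\end{proof}

\section{Rectifiability and uniqueness of blow-ups}\label{sec:rect}

From now on $n\ge3$, $k:=n-2$, and $u$ is a variational solution satisfying \eqref{eq:growth}. Whenever a point of $\Sigma^u$ is considered, we assume that $f$ satisfies Assumption \ref{ass}.

Put $U:=B_4\setminus\overline B_2$. We call a sequence $v_j$ \emph{admissible} if it is bounded in $W^{1,2}(B_6)$, vanishes in $\{x_n\le0\}$, satisfies $\liminf\|v_j\|_{L^2(U)}>0$, and, for some $N>1$,
\[
x\cdot\nabla v_j-Nv_j\to0\ \text{ in }L^2(U),\qquad\tfrac12\Delta(v_j^2)-|\nabla v_j|^2\to0\ \text{ in }L^1(U).
\]
For $r_j\to0$, the sequence $u_{r_j}$ is admissible at a point of $\cN^u$, and $\phi_{r_j}$ is admissible at a point of $\Sigma^u$.

\begin{lemma}\label{lem:adm}
Let $v_j$ be admissible, and put $d_j(e):=\min_{\lambda\in\R}\|\partial_ev_j-\lambda v_j\|_{L^2(U)}$. If $d_j(e)\to0$, then $\partial_ev_j\to0$ in $L^2(U)$. Moreover, $\liminf_j\sum_{i<n}d_j(e_i)^2>0$.
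\end{lemma}

\begin{proof}
Along a subsequence, $v_j$ converges weakly in $W^{1,2}(U)$ to a nonzero function $v$ that is homogeneous of degree $N$. Suppose $d_j(e)\to0$. The minimizing numbers $\lambda_j$ are bounded, and any limit $\lambda$ satisfies $\partial_ev=\lambda v$. The two sides have different degrees, so $\lambda=0$. This proves the first claim.

If the second claim fails, then along a subsequence $\partial_iv_j\to0$ strongly for all $i<n$, and $v=c(x_n^+)^N$ with $c\ne0$. Then $x_n\partial_nv_j$ converges strongly as well. Hence $\frac12\Delta(v^2)=|\nabla v|^2$ in $U\cap\{x_n>0\}$, which says that $N(N-1)=0$.
\end{proof}

For $x\in S^u$ and small $r$, define the continuous functions
\begin{align*}
\omega(x,r)&:=\Bigl(\int_{B_{5r}(x)}u^2\Bigr)^{-1}\min_\lambda\int_{B_{5r}(x)\setminus B_r(x)}\bigl((z-x)\cdot\nabla u-\lambda u\bigr)^2dz,\\
\kappa(x,r)&:=\Bigl(\int_{B_{6r}(x)}u^2\Bigr)^{-1}\sum_{i<n}\min_\lambda\int_{x+rU}(r\partial_iu-\lambda u)^2\,dz .
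\end{align*}

\begin{lemma}\label{lem:dini}
At every $x\in S^u$ we have $\omega(x,0^+)=0$, $\int_0\omega(x,r)\,dr/r<\infty$ and $\liminf_{r\to0^+}\kappa(x,r)>0$.
\end{lemma}

\begin{proof}
The last claim follows from Lemma \ref{lem:adm}. If $x\in\cN^u$, then $\int_{B_{5r}(x)}u^2\ge cr^{n+3}$, and \eqref{eq:weiss} gives
\begin{equation}\label{eq:omegaM}
\omega(x,r)\le C\bigl(M(x,5r)-M(x,r)\bigr).
\end{equation}
If $x\in\Sigma^u$, take $\lambda=\frac32+H(r)$. For $r<s<5r$, the values $J(s)$ are comparable, and $D(s)-\lambda=H(s)-H(r)+V(s)-\sqrt s$. So \eqref{eq:freq} gives $\omega(x,r)\le C(H(5r)-H(r))$. Finally, a bounded nondecreasing function $G$ satisfies
\begin{equation}\label{eq:tele}
\int_0^s\bigl(G(5r)-G(r)\bigr)\frac{dr}r\le\log5\,\bigl(G(5s)-G(0^+)\bigr).\qedhere
\end{equation}
\end{proof}

For a finite measure $\fm$, let $\beta_\fm^2(x,r):=r^{-k-2}\inf_L\int_{B_r(x)}\dist(y,L)^2\,d\fm(y)$, where $L$ runs over affine $k$-planes. We use the following result.

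\begin{theorem}[{\cite[Theorems 3.3 and 3.4]{NV17}}]\label{thm:NV}
There are dimensional constants $\delta_n>0$ and $C_n\ge1$ with the following property. Suppose that
\begin{equation}\label{eq:carleson}
\int_{B_t(y)}\int_0^t\beta_\fm^2(z,\tau)\frac{d\tau}\tau\,d\fm(z)\le\delta_nt^k\qquad\text{whenever }B_t(y)\subset B_{2r}(x).
\end{equation}
If $\fm=s^k\sum_j\delta_{x^j}$, with disjoint balls $B_s(x^j)\subset B_{2r}(x)$, then $\fm(B_r(x))\le C_nr^k$. If $\fm$ is the restriction of $\cH^k$ to a Borel set $E$, then $E\cap B_r(x)$ is countably $k$-rectifiable.
\end{theorem}

\begin{proposition}\label{prop:reif}
For every $\kappa_0>0$ there is $\eta_0>0$ with the following property. Let $E\subset S^u$ be compact, let $0<6r_0<\dist(E,\partial\Omega)$, and suppose that, for all $x\in E$,
\[
\kappa(x,r)\ge\kappa_0\quad\text{for }r\le r_0,\qquad\int_0^{r_0}\omega(x,r)\frac{dr}r\le\eta_0 .
\]
Then $E$ is countably $k$-rectifiable, and $\cH^k(E\cap B_r(x))\le C(n)r^k$ for all $x$ and all $r\le r_0/2$.
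\end{proposition}

\begin{proof}
\emph{Step 1. Approximation by planes.} Let $\fm$ be a finite measure on $E$, let $x\in E$, and let $r\le r_0$. Denote by $\mathsf P$ the orthogonal projection in $L^2(x+rU)$ onto the orthogonal complement of $u$. For $y\in E\cap B_r(x)$ we have $x+rU\subset B_{5r}(y)\setminus B_r(y)$ and $B_{5r}(y)\subset B_{6r}(x)$. Hence
\begin{equation}\label{eq:proj}
\bigl\|\mathsf P\bigl((\,\cdot-y)\cdot\nabla u\bigr)\bigr\|^2\le\omega(y,r)\int_{B_{6r}(x)}u^2 .
\end{equation}
Let $\bar y$ be the barycenter of $\fm$ in $B_r(x)$. Let $\lambda_1\ge\dots\ge\lambda_{n-1}$ be the eigenvalues of the form $e\mapsto\int_{B_r(x)}((y-\bar y)\cdot e)^2d\fm$ on $\Pi$, with orthonormal eigenvectors $e^i$. Then
\[
\int_{B_r(x)}\bigl((y-\bar y)\cdot e^i\bigr)\,\mathsf P\bigl((\,\cdot-y)\cdot\nabla u\bigr)\,d\fm(y)=-\lambda_i\,\mathsf P\partial_{e^i}u .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:proj},
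\[
\lambda_i\|\mathsf P\partial_{e^i}u\|^2\le\int_{B_r(x)}\omega(y,r)\,d\fm(y)\int_{B_{6r}(x)}u^2 .
\]
The sum $\sum_i\|\mathsf P\partial_{e^i}u\|^2$ does not depend on the orthonormal basis of $\Pi$. Summing over $i$, we find
\[
\beta_\fm^2(x,r)\le r^{-k-2}\lambda_{n-1}\le\frac n{\kappa_0}r^{-k}\int_{B_r(x)}\omega(y,r)\,d\fm(y).
\]

\emph{Step 2. The Carleson condition.} Let $s\ge0$ and $r\le r_0/2$. Suppose that $\beta_\fm(z,\tau)=0$ for $\tau\le s$ and $\fm$-a.e.\ $z$, and that $\fm(B_\tau(y))\le C_1\tau^k$ for all $y$ and $s<\tau\le4r$. By Step 1 and Fubini's theorem, for $s<t\le2r$ the left-hand side of \eqref{eq:carleson} is at most
\[
\frac n{\kappa_0}\int_s^t\tau^{-k}\int_{B_{2t}(y)}\fm(B_\tau(z))\,\omega(z,\tau)\,d\fm(z)\frac{d\tau}\tau\le\frac{2^kn\,C_1^2\eta_0}{\kappa_0}\,t^k .
\]
Below, $C_1$ depends only on $n$. So \eqref{eq:carleson} holds if $\eta_0$ is small in terms of $n$ and $\kappa_0$.

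\emph{Step 3. Induction on scales.} Let $\{x^j\}\subset E$ be $2s$-separated, and put $\fm:=s^k\sum_j\delta_{x^j}$. We claim that $\fm(B_r(x))\le C_nr^k$ for all $x$ and all $r=2^is\le r_0/2$. This is clear for $i=0$. If it holds for all smaller $i$, then a covering by boundedly many smaller balls gives the hypothesis of Step 2, with $C_1=C_1(n)$. The same is true for the restriction of $\fm$ to $B_r(x)$, and Theorem \ref{thm:NV} gives the claim for $i$.

Taking maximal separated subsets of $E\cap B_r(x)$ with $s=2^{-i}r$, and letting $i\to\infty$, gives the bound on $\cH^k(E\cap B_r(x))$. Step 2 now applies to the restriction of $\cH^k$ to $E$, with $s=0$, and Theorem \ref{thm:NV} gives rectifiability.
\end{proof}

The hypotheses of Proposition \ref{prop:reif} are closed conditions on $x$, by continuity and Fatou's lemma. By Lemma \ref{lem:dini}, $\cN^u$ and $\Sigma^u$ are covered by countably many compact sets that satisfy them. \emph{Both sets are therefore countably $k$-rectifiable.}

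\begin{lemma}\label{lem:tangent}
For $\cH^k$-a.e.\ $x^0\in S^u$ there is a $k$-dimensional subspace $T\subset\Pi$ such that, for every $e\in T$, $\partial_ev_r\to0$ in $L^2_\loc(\R^n\setminus\{0\})$ as $r\to0^+$. Here $v_r=u_r$ if $x^0\in\cN^u$, and $v_r=\phi_r$ if $x^0\in\Sigma^u$.
\end{lemma}

\begin{proof}
By Egorov's theorem, up to a null set we may assume that $x^0$ belongs to a compact rectifiable set $E\subset S^u$ of finite measure on which $\omega(\cdot,r)\to0$ uniformly. We may also assume that $E$ has an approximate tangent plane $T$ at $x^0$. For $e\in T$ with $|e|<1$, there are then $y^r\in E$ with $(y^r-x^0)/r\to e$. Apply \eqref{eq:proj} with $x=x^0$ to $y=x^0$ and to $y=y^r$, and subtract. After rescaling, this gives $\min_\lambda\|\partial_ev_r-\lambda v_r\|_{L^2(U)}\to0$. By Lemma \ref{lem:adm}, $\partial_ev_r\to0$ in $L^2(U)$. Since this holds for the whole family, scaling gives it on every annulus.
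\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}(iii) for $\cN^u$]
Let $x^0\in\cN^u$ and $T$ be as in Lemma \ref{lem:tangent}. By Lemma \ref{lem:compact}(iii), every blow-up equals $u_T$. So $u_r\to u_T$, and $\chi_{\{u_r>0\}}\to\chi_{\{u_T>0\}}$ in $L^1_\loc$. By uniform convergence, each compact subset of $\{u_T>0\}$ lies in $\{u_r>0\}$ for small $r$. By \eqref{eq:density}, each compact set disjoint from the closed wedge lies in $\{u_r=0\}$ for small $r$. For a graph, these two facts give the expansion of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:III}(ii)]
Let $x^0\in\Sigma^u$ and $T$ be as in Lemma \ref{lem:tangent}. Let $\phi_0$ be the weak limit of a sequence $\phi=\phi_r$. Then $\phi_0=\rho^Nw(\theta)$, where $w\ge0$ belongs to $H^1_0(0,\pi)$. Away from $T$, the gradient $\nabla_T\phi$ along $T$ converges strongly, and so does $\phi_\rho$, by Lemma \ref{lem:phi}(ii). By \eqref{eq:basic}, $|\nabla\phi|^2\to\frac12\Delta(\phi_0^2)$ in the sense of distributions.

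Let $\eta\in C_c^\infty(\{x_n>0\})$. We use the rescaled form of \eqref{eq:inner} with the vector field $\xi=\eta\,\partial_\theta$. The term with $F$ tends to zero. The term with $\chi$ equals $Q_r^2\int(\chi_{\{\phi>0\}}-1)\dv(x_n\xi)$, and it tends to zero because $V\to0$. What remains is $\int(\eta_\theta|\nabla\phi|^2-2\phi_\theta\nabla\eta\cdot\nabla\phi)\to0$, that is,
\[
\int\eta_\theta\bigl(2\phi_\rho^2+2|\nabla_T\phi|^2-|\nabla\phi|^2\bigr)-2\phi_\theta\bigl(\eta_\rho\phi_\rho+\nabla_T\eta\cdot\nabla_T\phi\bigr)\,dx\to0 .
\]
We can pass to the limit in every term. With $G:=w^2$, the limit of $2\phi_\rho^2-|\nabla\phi|^2$ is $-\frac12\rho^{2N-2}G''$, and the limit of $2\phi_\theta\phi_\rho$ is $N\rho^{2N-1}G'$. Since $dx$ contains the factor $\rho\,d\rho\,d\theta$, integration by parts gives
\[
G'''+4N^2G'=0\qquad\text{in }(0,\pi).
\]
As $w\in H^1_0$, we have $G(\theta)=o(\theta)$ at $0$. Hence $G=c^2\sin^2N\theta$, and $G(\pi)=0$ shows that $N$ is an integer. Since $N\ge3/2$, we have $N\ge2$. The constant $c$ is fixed by $\int_{\partial B_1}\phi_0^2=1$, so the limit is unique. It is locally Lipschitz and harmonic where positive, so the convergence is strong by the remark after \eqref{eq:basic}.
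\end{proof}

\section{The measure of the stagnation set}\label{sec:measure}

Fix $x^0\in\cN^u$. By continuity and monotonicity of $M$, there are $\delta_0,r_0>0$ such that $M(x,r)\le\Theta_0-\delta_0$ for all $r\le r_0$ and all $x$ in the compact set $K:=S^u\cap\overline B_{r_0}(x^0)$. By Lemma \ref{lem:compact}(i), a limit $u_0$ obtained from centers in $K$ does not vanish identically in any ball $B_s$. This has two consequences.

First, $\int_{B_r(x)}u^2\ge cr^{n+3}$ uniformly for $x\in K$. So \eqref{eq:omegaM} holds uniformly on $K$. Second, there is $\kappa_0>0$ such that $\kappa(x,r)\ge\kappa_0$ whenever $x\in K$, $r\le\kappa_0$ and $M(x,6r)-\Theta(x)\le\kappa_0$. Otherwise, by \eqref{eq:weiss}, the rescalings along a sequence of counterexamples would be admissible and would contradict Lemma \ref{lem:adm}.

By \eqref{eq:tele} and Proposition \ref{prop:reif}, there are therefore $\eta_1,s_1>0$ such that, for $s\le s_1$, the compact set
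\[
E_s:=\{x\in K:\Theta(x)\ge\Theta_S,\ M(x,s)\le\Theta_S+\eta_1\}
\]
satisfies
\begin{equation}\label{eq:Es}
\cH^k(E_s\cap B_{2s}(z))\le Cs^k\qquad\text{for all }z .
\end{equation}
It remains to count the points at which $u$ is far from a wedge on a long range of scales. Put
\[
d(x,r):=|M(x,r)-\Theta_S|+\inf_T\sup_{B_1}\bigl|r^{-3/2}u(x+r\,\cdot)-u_T\bigr| .
\]
We say that $x$ is \emph{$\delta$-pinched at scale $r$} if $M(x,r/\delta)-M(x,\delta r)\le\delta$.

\begin{lemma}\label{lem:split}
Given $\gamma,\eta\in(0,1)$, there is $\delta\in(0,r_0)$ with the following property. For $r\le\delta^2$ and any $z$, the points $x\in K\cap B_r(z)$ that are $\delta$-pinched at scale $r$ and satisfy $d(x,r)>\eta$ lie within distance $\gamma r$ of an affine $(k-1)$-plane.
\end{lemma}

\begin{proof}
Otherwise, for sequences $\delta_j\to0$ and $r_j\le\delta_j^2$, we find $k+1$ such points, each at distance at least $\gamma r_j$ from the affine hull of the preceding ones. Rescale by $r_j$ at the first point. By \eqref{eq:weiss}, the limit $u_0\not\equiv0$ is homogeneous of degree $3/2$ about $k+1$ affinely independent points of $\Pi$. So it is invariant along a $k$-dimensional subspace. By Lemma \ref{lem:compact}(iii), $d$ tends to zero at the first point, a contradiction.
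\end{proof}

\begin{lemma}\label{lem:count}
Let $\eta,\eps\in(0,1)$ and $s_0\le r_0$. For $s<s_0$, the set
\[
F(\eta,s_0,s):=\{x\in K:d(x,r)>\eta\text{ for all }r\in[s,s_0]\}
\]
can be covered by $Cs^{1-k-\eps}$ balls of radius $s$, with $C$ independent of $s$.
\end{lemma}

\begin{proof}
Let $\gamma<\frac12$, take $\delta$ from Lemma \ref{lem:split}, and put $t_i:=\gamma^i\min(s_0,\delta^2)$. We may assume that $t_j\le s<t_{j-1}$ for some $j\ge1$. The intervals $[\delta t_i,t_i/\delta]$ have bounded overlap, and $0\le M\le\Theta_0$. So each $x\in K$ fails to be pinched at no more than $\ell$ of the scales $t_i$, where $\ell=\ell(\gamma,\delta)$. Divide the set into at most $(j+1)^\ell$ classes, according to which of $t_0,\dots,t_{j-1}$ are pinched.

Consider the part of one class that lies in a ball of radius $t_i$. If $t_i$ is pinched, Lemma \ref{lem:split} covers it by $C(n)\gamma^{1-k}$ balls of radius $t_{i+1}$. Otherwise we use $C(n)\gamma^{-n}$ balls. In total we need at most $C(j+1)^\ell\gamma^{-n\ell}(C(n)\gamma^{1-k})^j$ balls of radius $t_j$. It suffices to choose $\gamma$ with $C(n)\le\gamma^{-\eps/2}$.
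\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{thm:II} and \ref{thm:III}]
We first prove the two statements that remain for $\cN^u$. It is enough to do so for $K$.

\emph{The exceptional set.} If $\liminf_{r\to0^+}d(x,r)=0$, then some blow-up at $x$ is a Stokes wedge, and $\Theta(x)=\Theta_S$. Every other point of $K$ lies in one of the countably many sets
\[
F_m:=\bigcap_{s<r_0/m}F\bigl(\tfrac1m,\tfrac{r_0}m,s\bigr),\qquad m\ge2 .
\]
By Lemma \ref{lem:count}, each $F_m$ has Hausdorff dimension at most $k-1=n-3$.

Let $n=3$, and suppose that some $F_m$ is uncountable. Then the graph of $\Theta$ over $F_m$ has a non-isolated point. So there are $x^j\ne x$ in $F_m$ with $x^j\to x$ and $\Theta(x^j)\to\Theta(x)$. By continuity and monotonicity of $M$, we have $M(x^j,\tau_j)\to\Theta(x)$ for every sequence $\tau_j\to0$. Hence, for any fixed $\delta$ and large $j$, both $x$ and $x^j$ are $\delta$-pinched at scale $r=2|x^j-x|$. Lemma \ref{lem:split} with $\gamma=\frac18$ then gives $|x^j-x|\le r/4$, which is false.

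\emph{Finite measure.} By the previous step, $\cH^k$-a.e.\ $x\in K$ has $\Theta(x)=\Theta_S$. Put $s_j:=2^{1-j}s_1$. Such a point belongs to $E_{s_j}$ for large $j$. If the first such index is $j\ge3$, then $M(x,r)>\Theta_S+\eta_1$ for $r\ge s_{j-1}$, so $x\in F(\eta_1,s_1,2s_j)$. By Lemma \ref{lem:count} with $\eps=\frac12$ and by \eqref{eq:Es},
\[
\cH^k(K)\le\cH^k(E_{s_2})+C\sum_{j\ge3}s_j^{1/2-k}\,s_j^k<\infty .
\]

Together with Sections \ref{sec:prelim} and \ref{sec:rect}, this proves Theorem \ref{thm:III}. Under the hypotheses of Theorem \ref{thm:II}, Theorem \ref{thm:I} gives \eqref{eq:growth} and $S^u=\cN^u$. So Theorem \ref{thm:II} follows from Theorem \ref{thm:III}(i).
\end{proof}

\end{document}
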